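\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\def\AA{\mathbb A}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cZ{\mathcal Z}

\begin{document}

\title[The sharp form of Igusa's bound]{Igusa's bound for non-rational singularities: the optimal logarithmic factor and the poles of maximal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal power of $m$ in Igusa's estimate for exponential sums modulo $p^m$, uniformly in $p$, for all non-rational hypersurface singularities. We also determine the poles of maximal order of Igusa's local zeta functions, with their leading coefficients, for all characters and over every $p$-adic field. This proves the twisted form of Veys' conjecture suggested by Cluckers, Musta\c{t}\u{a} and Nguyen.
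\end{abstract}

\maketitle

\section{Introduction}

\subsection*{}
Let $\cO$ be a ring of integers, $f\in\cO[x_1,\ldots,x_n]$ a non-constant polynomial, and $Z\subseteq\AA^n_\cO$ a closed subscheme with $f(Z(\CC))=\{0\}$. Let $L$ be a non-archimedean local field over $\cO$, with valuation ring $\cO_L$, uniformizer $\varpi$, and residue field $k_L$ of cardinality $q$ and characteristic $p$. For a nontrivial additive character $\psi$ of $L$, let $m=m_\psi$ be the least integer such that $\psi$ is trivial on $\varpi^m\cO_L$. Igusa's conjecture \cite{Igusa} concerns the exponential sums
\[
E^Z_{f,L,\psi}=\int_{\{x\in\cO_L^n\,\mid\,\overline x\in Z(k_L)\}}\psi(f(x))\,|dx|,
\]
where $\cO_L^n$ has measure $1$. Write $\sigma=\lct_Z(f)$ for the log canonical threshold of $f$ around $Z$. Cluckers, Musta\c{t}\u{a} and Nguyen \cite{CMN} proved that
\begin{equation}\label{eq:CMN}
|E^Z_{f,L,\psi}|\leq C\,m^{n-1}q^{-\sigma m}
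\end{equation}
for $m\geq2$ and $p$ large, with $C$ independent of $L$. They showed that the exponent $\sigma$ cannot be improved when $f=0$ has a non-rational singularity on $Z$.

They also point out that the factor $m^{n-1}$ is not always optimal \cite[\S3.4]{CMN}. Such a factor can only come from a pole of order $n$ of a local zeta function, and in \cite[\S3.3]{CMN} they ask where these poles lie when the zeta function is twisted by a character. In this paper we find the correct power of $m$ and describe all poles of order $n$.

\subsection{}
Let $D$ be the divisor of $f$, and let $h\colon Y\to\AA^n$ be a log resolution which is an isomorphism outside $D$. Over $\CC$, write
\[
h^*D=\sum_iN_iE_i,\qquad K_{Y/\AA^n}=\sum_i(\nu_i-1)E_i,\qquad E_I=\bigcap_{i\in I}E_i.
\]
Let $\mu$ be the largest size of a set $I$ such that $E_I$ meets $h^{-1}(Z)$ and $\nu_i=\sigma N_i$ for all $i\in I$. Put
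\[
\kappa=\mu\ \text{ if }\sigma<1,\qquad \kappa=\mu-1\ \text{ if }\sigma=1.
\]
By the Koll\'ar--Shokurov connectedness theorem, $\kappa=0$ exactly when $(\AA^n,D)$ is purely log terminal around $Z$, that is, when $D$ has rational singularities there (see \cite[Chapter~5]{KM}).

\begin{thm}\label{thm:sums}
Suppose that $\kappa\geq1$. There are constants $C$ and $M$ such that
\begin{equation}\label{eq:sharp}
|E^Z_{f,L,\psi}|\leq C\,m^{\kappa-1}q^{-\sigma m}
\end{equation}
for all $L$ with $p>M$ and all $\psi$ with $m=m_\psi\geq2$. Both exponents are optimal: for infinitely many primes $p$, with $L=\QQ_p$, we have
\[
\limsup_{m\to\infty}\ \max_{m_\psi=m}\ \frac{|E^Z_{f,L,\psi}|}{m^{\kappa-1}p^{-\sigma m}}>0.
\]
\end{thm}

\subsection{}
Now let $f$ have coefficients in any field $F$ that embeds in $\CC$, for instance a number field or a $p$-adic field. By a $p$-adic field we mean a finite extension of $\QQ_p$. We call a geometric point of $Y$ a \emph{corner} if it lies on $n$ of the divisors $E_i$, all with the same ratio $\nu_i/N_i$. The images of the corners in $\AA^n$ are the \emph{maximal points} of $f$. They form a finite set, which does not depend on $h$ (see \S\ref{sec:corners}).

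For a $p$-adic field $L\supseteq F$, a Schwartz--Bruhat function $\Phi$ on $L^n$, and a quasi-character $\omega$ of $L^\times$, Igusa's local zeta function is the meromorphic continuation of
\[
\cZ_\Phi(\omega)=\int_{L^n}\Phi(x)\,\omega(f(x))\,|dx|.
\]
Its poles have order at most $n$. The following theorem has no exceptional primes.

\begin{thm}\label{thm:poles}
If the support of $\Phi$ contains no maximal point, then $\cZ_\Phi$ has no pole of order $n$.

Let $x\in F^n$ be a maximal point. Then $\lct_x(f)=1/N$ for an integer $N$. Moreover, there are a rational number $R>0$, a finite Galois extension $F'/F$, and an element $c\in F'^\times$ with the following property. For every $p$-adic field $L\supseteq F$, every $\Phi$ whose support contains no maximal point other than $x$, and every $\omega$, we have
\begin{equation}\label{eq:leading}
\lim_{s\to0}s^n\cZ_\Phi(\omega|\cdot|^s)=\Big(\frac{1-q^{-1}}{\log q}\Big)^nR\,\omega(c)\,\Phi(x)
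\end{equation}
if $F'$ embeds in $L$ over $F$ and $\omega^N=|\cdot|^{-1}$, and the limit is $0$ otherwise. We have $c^2\in F$, and $c\in F$ if $N$ is even.
\end{thm}

If $N$ is odd and $\omega^N=|\cdot|^{-1}$, then $\omega(-1)=1$. Hence $\omega(c)$ never depends on the embedding. Applying the theorem with $F=L$ at each maximal point gives all poles of order $n$ for an arbitrary $\Phi$.

\begin{cor}\label{cor:veys}
Let $\chi$ be a character of $\cO_L^\times$ of order $d$, and put $\ac(y)=y\varpi^{-\ord y}$. If $s_0$ is a pole of order $n$ of $\int\Phi\,\chi(\ac f)|f|^s|dx|$, then
\[
\Re(s_0)=-\lct_x(f)=-\frac1{dk}
\]
for some positive integer $k$ and some $x$ in the support of $\Phi$. If $f$ has coefficients in $\cO$, if $\Phi$ is the characteristic function of $(\varpi\cO_L)^n$, and if $p$ is large, then $x=0$.
\end{cor}

Near a maximal point, the exponential sums of $f$ agree to leading order with those of a monomial.

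\begin{cor}\label{cor:monomial}
In Theorem \ref{thm:poles}, let $n\geq2$ and $F'\subseteq L$. If $U$ is a small enough compact open neighborhood of $x$, then as $m=m_\psi\to\infty$,
\[
\int_U\psi(f)\,|dx|=N^nR\int_{\cO_L^n}\psi\big(c\,(y_1\cdots y_n)^N\big)|dy|+O_{f,L,U}\big(m^{n-2}q^{-m/N}\big).
\]
\end{cor}

\subsection{Remarks on earlier work}
For a fixed prime, the relation between exponential sums and poles is due to Igusa (see \cite[\S1.4]{Denef}). For polynomials that are non-degenerate with respect to their Newton polyhedron, uniform bounds with a refined power of $m$ go back to Denef and Sperber \cite{DS}. Veys' conjecture on poles of order $n$ was proved by Nicaise and Xu \cite{NX}, and Laeremans and Veys \cite{LV} showed that these poles have the form $-1/N$. In the twisted case, \cite[\S3.3]{CMN} proves $\lct_Z(f)\leq1/d$, assuming that $-\lct_Z(f)$ is a pole of order $n$ for arbitrarily large primes. For the monodromy conjecture at poles of order $n$ and $n-1$, see \cite{MTV, Esterov}. Leading Laurent coefficients are expressed through residues on strata, in much greater generality, by Chambert-Loir and Tschinkel \cite{CLT}.

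Our proofs rest on three results from birational geometry: the bound on log canonical thresholds in \cite{CMN}, the main theorem of \cite{NX}, and Koll\'ar's comparison of minimal log canonical centers \cite{Kollar}. For $\sigma<1$, Theorem \ref{thm:sums} follows from the method of \cite{CMN} with a more careful count. For $\sigma=1$ one needs an additional cancellation, which comes from Proposition \ref{prop:gcd}.

These results complete the picture in \cite{CMN}, but they fall short of the larger problems that motivate it. We prove nothing about Igusa's conjecture for rational singularities, about the monodromy conjecture in general, or about local-global principles.

\section{Log canonical places}

We use the terminology of \cite{KM}. Throughout, we will need the following form of \cite[Theorem~1.1]{CMN}, in which $Z$ may be any closed subset of $D$ over $\CC$.

\begin{thm}[\cite{CMN}]\label{thm:power}
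Let $S$ be a component of $E_I$ that meets $h^{-1}(Z)$, with $I\neq\emptyset$. Write $f\circ h=u\prod_{i\in I}y_i^{N_i}$ at the generic point of $S$, where $y_i$ is an equation of $E_i$. Suppose that $d>1$ divides $N_i$ for all $i\in I$ and that $u|_S$ is a $d$th power in $\CC(S)$. Then, with $\sigma=\lct_Z(f)$,
\[
\sigma\leq\frac1d+\sum_{i\in I}(\nu_i-\sigma N_i).
\]
\end{thm}

\subsection{Residues and volumes}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$ over a field $F$ of characteristic zero. Let $\eta$ be a generator of $\cO_X(r(K_X+\Delta))$ with $r$ even, viewed as a rational $r$-canonical form. The pair has a $\QQ$-factorial crepant dlt model $(X',\Delta')$, on which all exceptional divisors have coefficient $1$ \cite[Proposition~5]{Kollar}. The log canonical centers of this model are the strata of $\lfloor\Delta'\rfloor$. On each stratum $S$ we have the iterated Poincar\'e residue $\Res_S\eta$.

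\begin{thm}[{\cite[Theorems 1 and 10, Proposition 14]{Kollar}}]\label{thm:kollar}
Let $x\in X(F)$ be a log canonical center, and consider the minimal strata that map to $x$.
\begin{enumerate}
\item Any two of them are related by a birational map which identifies the residues of $\eta$.
\item The algebraic closure of $F$ in their function field is Galois over $F$.
\item Every stratum whose image contains $x$ contains one of them.
\end{enumerate}
\end{thm}

We now take $F=\CC$ and restate (1) in a way that can be used on any log resolution and on finite covers. By an \emph{lc valuation} we mean a quasi-monomial valuation of log discrepancy zero. On a log resolution or on a crepant dlt model, these are exactly the monomial valuations at the generic points of the strata of the divisors of log discrepancy zero; see \cite[\S\S3 and 5]{JM}.

Let $v$ be a quasi-monomial valuation, with value group $\Gamma_v\simeq\ZZ^k$ and residue field $\CC(v)$. Choose rational functions $y_1,\ldots,y_k$ whose values form a basis of $\Gamma_v$, and $z_1,\ldots,z_{n-k}$ of value $0$ whose residues form a transcendence basis of $\CC(v)$. Write
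\[
\eta=a\,\Omega^{r},\qquad \Omega=\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_k}{y_k}\wedge dz_1\wedge\cdots\wedge dz_{n-k}.
\]
The log discrepancy of $v$ is $v(a)/r$. If it is zero, we put
\[
\Res_v\eta=\overline a\,(d\overline z_1\wedge\cdots\wedge d\overline z_{n-k})^r,
\qquad
\vol(v)=\int|\Res_v\eta|^{2/r}\in(0,\infty],
\]
where we integrate over a smooth projective model of $\CC(v)$.

These definitions are independent of the choices. Indeed, changing the $z_j$ multiplies $\Omega$ by a function of value $0$ whose residue is the Jacobian of the change of the $\overline z_j$. Replacing the $y_i$ by functions whose values span a subgroup of index $e$ multiplies $\Omega$ by a function of value $0$ with residue $\pm e$. If $v$ is monomial at a stratum $S$ with $\QQ$-linearly independent weights, then $\CC(v)=\CC(S)$ and $\Res_v\eta=\Res_S\eta$.

\begin{lem}\label{lem:vol}
All lc valuations of finite volume centered at a given closed point $x$ have the same volume.
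\end{lem}

\begin{proof}
Such a valuation $v$ is monomial at a stratum $S\subseteq X'$ mapping to $x$. If its weights were $\QQ$-linearly dependent, then $\CC(v)=\CC(S)(t_1,\ldots,t_j)$ with $j\geq1$, and $\Res_v\eta$ would be the product of $\Res_S\eta$ and $(\bigwedge_i dt_i/t_i)^r$. This has infinite volume, so $\Res_v\eta=\Res_S\eta$. If $S$ were not minimal, this form would have a pole of order $r$ along a divisor, and the volume would again be infinite. Thus $S$ is minimal, and Theorem \ref{thm:kollar}(1) applies.
\end{proof}

\begin{lem}\label{lem:cover}
Let $\pi\colon(\widehat X,\widehat\Delta)\to(X,\Delta)$ be a finite surjective crepant morphism of log canonical pairs, and compute volumes on $\widehat X$ using $\pi^*\eta$. Let $\widehat v$ extend an lc valuation $v$. Then $\widehat v$ is an lc valuation and
\[
\vol(\widehat v)=[\Gamma_{\widehat v}:\Gamma_v]^2\,[\CC(\widehat v):\CC(v)]\,\vol(v).
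\]
\end{lem}

\begin{proof}
The extension $\widehat v$ is Abhyankar, hence quasi-monomial. The values of the $y_i$ chosen for $v$ span a subgroup of $\Gamma_{\widehat v}$ of index $e=[\Gamma_{\widehat v}:\Gamma_v]$. By the rule above, $\widehat v$ has log discrepancy zero and $\Res_{\widehat v}\pi^*\eta$ is $e^r$ times the pull-back of $\Res_v\eta$. Integration gives the formula.
\end{proof}

\subsection{The case of threshold one}
We return to the notation of Theorem \ref{thm:sums}.

\begin{prop}\label{prop:gcd}
Suppose that $\sigma=1$. Let $I$ be a set of size $\mu$ such that $E_I$ meets $h^{-1}(Z)$ and $\nu_i=N_i$ for all $i\in I$. Then $\gcd(N_i\mid i\in I)=1$.
\end{prop}

\begin{proof}
Let $S$ be a component of $E_I$ that meets $h^{-1}(Z)$. If $j\notin I$ and $\nu_j=N_j$, then $h(S\cap E_j)$ misses $Z$ by the maximality of $\mu$. We may therefore restrict to an open neighborhood $X$ of $Z$ over which $(X,D)$ is log canonical and $S$ meets no such $E_j$.

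Next we cut $X$ by $\dim h(S)$ general hyperplanes. By Bertini's theorem, $h$ restricts to a log resolution with the same numerical data. After replacing $S$ by a component of its restriction, we may assume that $S$ is projective and maps to a closed point $x$. Shrinking $X$ around $x$, we choose a generator $\eta$ of $\cO_X(2(K_X+D))$.

We define two lc valuations centered at $x$. Let $v_1$ be monomial at $S$, with $\QQ$-linearly independent weights. Every other $E_j$ that meets $S$ has $\nu_j-N_j>0$, so $\vol(v_1)$ is finite.

For the second one, note that $D$ is reduced, since $(X,D)$ is log canonical. On a dlt model, the strict transform of a component of $D$ through $x$ is a stratum. By Theorem \ref{thm:kollar}(3), it contains a minimal stratum over $x$. Let $v_2$ be monomial at this minimal stratum, with $\QQ$-linearly independent weights. A minimal stratum with its different is klt, so $\vol(v_2)$ is finite. Lemma \ref{lem:vol} gives
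\[
\vol(v_1)=\vol(v_2)=:V>0.
\]

Suppose that a prime $\ell$ divides $N_i$ for all $i\in I$. Consider
\[
\widehat X=\{\tau^\ell=f\}\subseteq X\times\AA^1,\qquad \widehat D=\operatorname{div}(\tau).
\]
Since $D$ is reduced, the hypersurface $\widehat X$ is irreducible and regular in codimension one, hence normal. The map $(\widehat X,\widehat D)\to(X,D)$ is crepant, so the pair upstairs is log canonical \cite[Proposition~5.20]{KM}. Choose extensions $\widehat v_1$ and $\widehat v_2$. Both are centered at the unique point over $x$.

We have $f=ug^\ell$ with $v_1(u)=0$. The extension of function fields is thus generated by an $\ell$th root of a unit for $v_1$, so $\Gamma_{\widehat v_1}=\Gamma_{v_1}$. Lemma \ref{lem:cover} gives $\vol(\widehat v_1)\leq\ell V$.

On the other hand, $f$ has multiplicity $1$ along one of the divisors defining $v_2$. Hence $\widehat v_2(\tau)=v_2(f)/\ell$ is not in $\Gamma_{v_2}$, the ramification index is $\ell$, and $\vol(\widehat v_2)=\ell^2V$. The two volumes are finite and different, which contradicts Lemma \ref{lem:vol} for $(\widehat X,\widehat D)$.
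\end{proof}

\subsection{Corners}\label{sec:corners}
Nicaise and Xu \cite[Theorem~2.4]{NX} proved that the common ratio $\nu_i/N_i$ at a corner over $x$ equals $\lct_x(f)$. A monomial valuation at this corner with $\QQ$-linearly independent weights is therefore an lc valuation of rational rank $n$ for the pair $(\AA^n,\lct_x(f)D)$ near $x$. Its center on any other log resolution is again a corner. This shows that the maximal points do not depend on $h$.

In coordinates $y_1,\ldots,y_n$ defining the divisors through a corner $P$, write
\begin{equation}\label{eq:local}
f\circ h=u\prod_iy_i^{N_i},\qquad h^*(dx)=b\prod_iy_i^{\nu_i-1}\,dy,
\end{equation}
where $u$ and $b$ are units.

\begin{prop}\label{prop:corners}
Let $x\in F^n$ be a maximal point and put $N=1/\lct_x(f)$. Over a neighborhood of $x$ there is a log resolution, defined over $F$, whose corners all map to $x$ and satisfy the following.
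\begin{enumerate}
\item At each corner, $\gcd_i(N_i)=N$ and $\gcd_i(\nu_i)=1$.
\item The corners form a disjoint union of copies of $\Spec F'$, for a finite Galois extension $F'/F$.
\item The number $c_P=u(P)/b(P)^N$ is independent of $P$ if $N$ is even, and independent of $P$ up to sign if $N$ is odd.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\sigma=1/N$. Choose a neighborhood $X$ of $x$ that contains no other maximal point and on which $(X,\sigma D)$ is log canonical. Let $(X',\Delta')$ be a crepant dlt model over $F$. Since $X$ is smooth, the exceptional locus of $X'\to X$ is a divisor. It lies over $D$, so the support of $\Delta'$ is the inverse image of $D$.

Let $Y\to X'$ be a projective log resolution which is an isomorphism over the simple normal crossings locus \cite[Theorem~10.45]{KollarBook}. Its exceptional divisors have positive log discrepancy. Hence the corners of $Y$ are exactly the geometric points of the zero-dimensional strata of $\lfloor\Delta'\rfloor$. Assertion (2) now follows from parts (1) and (2) of Theorem \ref{thm:kollar}.

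For (1), let $g=\gcd_i(N_i)$ at a corner $P$. Since $\nu_i=\sigma N_i$, we have $\sigma g=\gcd_i(\nu_i)\geq1$. We claim that $\sigma\leq1/g$. This is clear for $g=1$. For $g>1$, the complex number $u(P)$ is a $g$th power, so the claim is Theorem \ref{thm:power} with $Z=\{x\}$, $S=\{P\}$ and $d=g$. Thus $\sigma g=1$.

For (3), let $r=N$ if $N$ is even and $r=2N$ if $N$ is odd. The form $\eta=(dx)^r/f^{r/N}$ generates $\cO_X(r(K_X+\sigma D))$, and its residue at $P$ is $c_P^{-r/N}$. By Theorem \ref{thm:kollar}(1), applied over the algebraic closure of $F$, this residue is independent of $P$.
\end{proof}

\section{Local zeta functions and exponential sums}

\subsection{}
We recall the formulas that we need from \cite[Proposition~1.4.4, Theorems~3.3 and~3.4]{Denef}; see also \cite[\S3.1]{CMN}. Put $t=q^{-s}$, and for a character $\chi$ of $\cO_L^\times$ write
\[
\cZ_\chi(t)=\int_{\{x\in\cO_L^n\,\mid\,\overline x\in Z(k_L)\}}\chi(\ac f)|f|^s|dx|=\sum_jz_\chi(j)t^j.
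\]
If $c(\chi)$ denotes the conductor of $\chi$, then
\begin{equation}\label{eq:fourier}
E^Z_{f,L,\psi}=\sum_{j\geq m}z_1(j)-\frac{z_1(m-1)}{q-1}+\sum_{\chi\neq1}g_{\chi,\psi}\,z_\chi(m-c(\chi)).
\end{equation}
Here the $g_{\chi,\psi}$ are normalized Gauss sums of modulus at most $1$, and of modulus $q^{1/2}/(q-1)$ when $c(\chi)=1$.

For $p$ large, Denef's formula reads
\begin{equation}\label{eq:denef}
\cZ_\chi(t)=\sum_Sc_{S,\chi}\prod_{i\in I}\frac{q^{-\nu_i}t^{N_i}}{1-q^{-\nu_i}t^{N_i}},
\end{equation}
where $S$ runs over the components of the $E_I$, for $I\neq\emptyset$, that meet $h^{-1}(Z)$. We have $c_{S,\chi}=0$ unless $c(\chi)=1$, the order of $\chi$ divides $N_i$ for all $i\in I$, and the reduction of $S$ is defined over $k_L$. In that case
\[
c_{S,\chi}=\frac{(q-1)^{\#I}}{q^n}\sum_a\chi(u(a)),
\]
where $a$ runs over the $k_L$-points of $S$ that lie over $Z$ and on no $E_j$ with $j\notin I$. In particular, the number of nonzero $c_{S,\chi}$ is bounded, and $c_{S,\chi}\ll1$. Here and in the next proof, implied constants depend only on $f$, $Z$ and $h$.

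\subsection{Proof of Theorem \ref{thm:sums}}
Fix $S$ and $I$ as in \eqref{eq:denef}. For $i\in I$ put $a_i=\nu_i-\sigma N_i\geq0$, and let
\[
a_S=\sum_{i\in I}a_i,\qquad I_0=\{i\in I\mid a_i=0\}.
\]
The coefficient of $t^j$ in the product in \eqref{eq:denef} is $q^{-\sigma j}\gamma(j)$, where $\sum_j\gamma(j)t^j=G(t)H(t)$ and
\[
G(t)=\prod_{i\in I_0}\frac{t^{N_i}}{1-t^{N_i}},\qquad
H(t)=\prod_{i\in I\smallsetminus I_0}\frac{q^{-a_i}t^{N_i}}{1-q^{-a_i}t^{N_i}}.
\]
The series $G$ does not depend on $q$. The series $H$ has non-negative coefficients, whose sum is $H(1)\ll q^{-a_S}$. Therefore
\begin{equation}\label{eq:gamma}
0\leq\gamma(j)\ll q^{-a_S}(j+1)^{\max(\#I_0-1,\,0)}.
\end{equation}
The contribution of $S$ to \eqref{eq:fourier} is $c_{S,1}A+\sum_{\chi\neq1}B_\chi$, with
\[
A=\sum_{j\geq m}q^{-\sigma j}\gamma(j)-\frac{q^{-\sigma(m-1)}\gamma(m-1)}{q-1},\qquad
B_\chi=g_{\chi,\psi}\,c_{S,\chi}\,q^{-\sigma(m-1)}\gamma(m-1).
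\]

\noindent\textbf{Case 1.} Suppose that $\#I_0\leq\kappa$. Since $\kappa\geq1$ and $0<\sigma\leq1$, the bound \eqref{eq:gamma} gives
\[
A\ll m^{\kappa-1}q^{-\sigma m},\qquad
B_\chi\ll|c_{S,\chi}|\,q^{\sigma-\frac12-a_S}\,m^{\kappa-1}q^{-\sigma m}.
\]
It remains to see that $|c_{S,\chi}|q^{\sigma-1/2-a_S}\ll1$, and here we follow \cite{CMN}. If $u|_S$ is a $d$th power for some $d>1$ dividing all $N_i$ with $i\in I$, then $\sigma\leq\frac12+a_S$ by Theorem \ref{thm:power}, and we are done.

Otherwise we have $c_{S,\chi}\ll q^{-1/2}$, which suffices because $\sigma\leq1$. Indeed, if $S\not\subseteq h^{-1}(Z)$, then the sum defining $c_{S,\chi}$ has $O(q^{\dim S-1})$ terms. If $S\subseteq h^{-1}(Z)$, then the Kummer cover defined by $u$, of degree the order of $\chi$, is geometrically irreducible. The sum is then $O(q^{\dim S-1/2})$ by the Lang--Weil estimates \cite[Corollary~3.3]{CMN}.

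\smallskip
\noindent\textbf{Case 2.} Suppose that $\#I_0>\kappa$. Then $\sigma=1$ and $\#I_0=\mu=\kappa+1$. By Proposition \ref{prop:gcd}, the $N_i$ with $i\in I_0$ have no common factor. Hence $B_\chi=0$ for all $\chi\neq1$.

For the same reason, $t=1$ is the only pole of $G$ of order $\kappa+1$. All poles of $(1-t)G(t)$ are thus roots of unity and have order at most $\kappa$. Multiplying by $H$, we find
\[
|\gamma(j)-\gamma(j-1)|\ll j^{\kappa-1}\qquad(j\geq1).
\]
Since $\sum_{j\geq m}q^{-j}=q^{-(m-1)}/(q-1)$, it follows that
\[
A=\sum_{j\geq m}q^{-j}\big(\gamma(j)-\gamma(m-1)\big)\ll\sum_{j\geq m}(j-m+1)j^{\kappa-1}q^{-j}\ll m^{\kappa-1}q^{-m}.
\]
Summing over $S$ proves \eqref{eq:sharp}.

\smallskip
We turn to optimality. Choose $I$ of size $\mu$ as in the definition of $\mu$, and an algebraic point $P\in E_I\cap h^{-1}(Z)$. Let $p$ be a large prime that splits completely in a number field containing $\cO$ over which $P$ and the $E_i$ are defined. Take $L=\QQ_p$.

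The integral $\cZ_1$ converges for real $s>-\sigma$. Its integrand is non-negative, and a neighborhood of $P$ contributes at least a positive constant times $(s+\sigma)^{-\mu}$ as $s$ decreases to $-\sigma$. So $\cZ_1(t)$ has a pole of order $\mu$ at $t=q^\sigma$.

Let $e_m$ be the average of $E^Z_{f,L,\psi}$ over the characters $y\mapsto\psi(zy)$ with $z\in\cO_L^\times$, where $m_\psi=m$. Then $e_m=\sum_{j\geq m}z_1(j)-z_1(m-1)/(q-1)$, and hence
\[
\sum_{m\geq1}e_mt^{m-1}=\frac{\cZ_1(1)}{1-t}+\frac{(t-q)\cZ_1(t)}{(q-1)(1-t)}.
\]
The right-hand side has a pole of order $\kappa\geq1$ at $t=q^\sigma$. If we had $e_m=o(m^{\kappa-1}q^{-\sigma m})$, the left-hand side would be $o((q^\sigma-t)^{-\kappa})$ as $t$ increases to $q^\sigma$. This contradiction completes the proof.\qed

\subsection{Poles of order $n$}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
We use Igusa's computation on a log resolution \cite[\S1.3]{Denef}. Divide the inverse image of the support of $\Phi$ in $Y(L)$ into finitely many disjoint coordinate polydiscs. We may assume that on each of them \eqref{eq:local} holds, with $(N_i,\nu_i)=(0,1)$ for the coordinates that do not define a component of $h^*D$, and that $\omega(u)$, $|u|$, $|b|$ and $\Phi\circ h$ are constant.

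The polydisc centered at $P$ contributes to $\cZ_\Phi(\omega|\cdot|^s)$ the quantity
\begin{equation}\label{eq:disc}
\Phi(h(P))\,\omega(u(P))\,|u(P)|^s\,|b(P)|\prod_{i=1}^n\int_{\varpi^{e}\cO_L}\theta_i(y)|y|^{N_is}\frac{|dy|}{|y|},
\end{equation}
where $\theta_i=\omega^{N_i}|\cdot|^{\nu_i}$. The $i$th factor is holomorphic at $s=0$ unless $\theta_i=1$. In that case it has a simple pole, with residue $(1-q^{-1})/(N_i\log q)$. If all $\theta_i$ are trivial, then taking absolute values shows that the $N_i$ are nonzero and the ratios $\nu_i/N_i$ coincide, so $P$ is a corner. This proves the first assertion.

For the second, we may now assume that $\Phi$ is supported in a small neighborhood of $x$, and use the resolution of Proposition \ref{prop:corners}. Let $F'$ be as in that proposition, let $c=c_P$ for one corner $P$, and put
\[
R=\sum_P\ \prod_{E_i\ni P}\frac1{N_i},
\]
where the sum is over all corners. The Galois group permutes the corners, so part (3) of the proposition gives $c^2\in F$, and $c\in F$ if $N$ is even.

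If $F'$ does not embed in $L$, then no corner is $L$-rational and the limit is zero. If it does, then all corners are $L$-rational, because $F'/F$ is Galois. At each corner we have $\theta_i=(\omega^N|\cdot|)^{\nu_i}$ and $\gcd_i(\nu_i)=1$. Hence all $\theta_i$ are trivial if and only if $\omega^N=|\cdot|^{-1}$. For such $\omega$,
\[
\omega(u(P))\,|b(P)|=\omega\big(u(P)/b(P)^N\big)=\omega(c_P)=\omega(c),
\]
where for odd $N$ we use $\omega(-1)=1$. Adding the contributions \eqref{eq:disc} gives \eqref{eq:leading}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:veys}]
Write $\Phi$ as a sum of functions whose supports lie in that of $\Phi$ and contain at most one maximal point each. Apply Theorem \ref{thm:poles} with $F=L$ and $\omega=(\chi\circ\ac)|\cdot|^{s_0}$. We obtain a maximal point $x$ in the support of $\Phi$ such that $\omega^N=|\cdot|^{-1}$, where $N=1/\lct_x(f)$. Restricting to $\cO_L^\times$ gives $d\mid N$, and taking absolute values gives $\Re(s_0)=-1/N$.

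If $f$ has coefficients in $\cO$, its maximal points are finitely many algebraic points. For $p$ large, none of them other than $0$ lies in $(\varpi\cO_L)^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monomial}]
Take $U$ so small that it contains no other maximal point, that $f$ has no nonzero critical value on $U$, and that $\nu_i/N_i\geq1/N$ for every $E_i$ meeting $h^{-1}(U)$.

The monomial $c(y_1\cdots y_n)^N$ has a single corner, with invariants $N$, $N^{-n}$ and $c$ in place of $N$, $R$ and $c$. Subtract $N^nR$ times its zeta function over $\cO_L^n$ from the zeta function of $f$ over $U$. By Theorem \ref{thm:poles}, for each $\chi$ the difference has poles of order at most $n-1$. These poles have real part at most $-1/N$, so the coefficient of $t^j$ in the difference is $O(j^{n-2}q^{-j/N})$.

Formula \eqref{eq:fourier} holds for both integrals, and only finitely many $\chi$ contribute to it \cite[\S1.4]{Denef}. The corollary follows.
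\end{proof}

\begin{remark}
In Corollary \ref{cor:veys} one cannot replace $\lct_x(f)$ by $\lct_Z(f)$ for an arbitrary $Z$. Let $f=(x_1x_2)^2(x_1-1)^3$ and let $Z$ be its zero locus. Then $\lct_Z(f)=1/3$. However, the origin is the only maximal point, and it gives a double pole at $s=-1/2$ for a quadratic character.
\end{remark}

\begin{remark}
Theorems \ref{thm:sums} and \ref{thm:poles} show that, for non-rational singularities, the factor $m^{n-1}$ in \eqref{eq:CMN} is needed exactly when $\sigma=1/N$ for an integer $N\geq2$ and this threshold is attained at a maximal point on $Z$.
\end{remark}

\end{document}
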